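\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[left=30mm,right=30mm,bottom=27mm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\dl}{\delta}
\newcommand{\ld}{\lambda}
\newcommand{\Ld}{\Lambda}
\newcommand{\s}{\sigma}
\newcommand{\les}{\lesssim}
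\newcommand{\cj}{\overline}
\newcommand{\ind}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fF}{\mathfrak{F}}

\begin{document}

\title[Probabilistic well-posedness of NLS without gauge invariance]
{Sharp probabilistic well-posedness of periodic nonlinear Schr\"odinger equations without gauge invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study nonlinear Schr\"odinger equations (NLS) on $\T^d$, $d\ge2$, with Gaussian initial data of regularity $s$ and nonlinearities that are not gauge invariant. For $|u|^2-\fint|u|^2$ we prove almost sure local well-posedness for $s>-\frac12$ in every dimension, and we show that the third Picard iterate diverges for $s\le-\frac12$. The threshold is therefore given neither by the probabilistic scaling nor by variance blowup. For $\cj u^p$, $p\ge2$, we prove almost sure local well-posedness, with no renormalization, in the whole probabilistically subcritical range $s>-\frac1{p-1}$, and this is sharp in the same sense. For the non-resonant part of an arbitrary polynomial of degree $p$ we obtain the range $s>-1/(2\lfloor p/2\rfloor)$, which is the whole subcritical range when $p$ is odd. The proof uses no ansatz for the solution. We show that the full Picard series converges, by combining the Gaussian Poincar\'e inequality with translation invariance and a scheme that doubles the order at each step.
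\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{NLS with random initial data}

Let $d\ge2$ and $\T^d=(\R/2\pi\Z)^d$. This paper concerns the problem
\begin{equation}\label{NLS}
\begin{cases}
i\partial_tu+\Delta u=\NN(u)\\
u|_{t=0}=u_0^\omega,
\end{cases}
\qquad\quad
u_0^\omega(x)=\sum_{k\in\Z^d}\frac{g_k(\omega)}{\jb k^{s+\frac d2}}e^{ik\cdot x},
\end{equation}
where $\NN$ has degree $p\ge2$ in $(u,\cj u)$ and the $g_k$ are independent standard complex Gaussians. Almost surely, $u_0^\omega\in H^\s(\T^d)$ exactly when $\s<s$. We ask how small $s$ can be.

The subject goes back to Bourgain \cite{Bour96}, who treated the Wick-ordered cubic equation for $d=2$ and $s=0$. Deng, Nahmod, and Yue \cite{DNY2} identified the probabilistic scaling exponent
\[
s_{\rm pr}=-\frac1{p-1},
\]
which in high dimensions lies far below the deterministic exponent $\frac d2-\frac2{p-1}$. With their theory of random tensors \cite{DNY3}, they proved almost sure local well-posedness for all $s>s_{\rm pr}$ when $\NN$ is the Wick ordering of $|u|^{p-1}u$ and $p$ is odd. See \cite{Luo} for non-algebraic powers. The heuristic leading to $s_{\rm pr}$ applies to any polynomial \cite{DNY5}, but these theorems concern gauge-invariant equations.

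Much less is known without gauge invariance. Liu \cite{Liu} considered $\NN(u)=|u|^2-\fint|u|^2$ on $\T^2$, where $\fint$ is the spatial average; his parameter is $\alpha=-s$. He obtained almost sure local well-posedness for $s>-\frac12$ and showed that the variance of the second Picard iterate blows up for $s\le-\frac34$, although $s_{\rm pr}=-1$. He left the range in between open. He also suggested that the nonlinearity $\cj u^2$ should allow some $s\le-\frac12$; for this nonlinearity he later proved deterministic well-posedness in $H^s(\T^2)$ for $s>-\frac23$ \cite{Liu2}. In dimension $d$, the variance blowup exponent for $|u|^2$ is $-\frac{d+1}4$, and it is proposed in \cite{DNY5} as the main source of deviation from $s_{\rm pr}$. Variance blowup has since been studied in \cite{LLOT,LLLOT,OT}; see also \cite{OO}. To our knowledge, there has been no well-posedness result for these equations with the data \eqref{NLS} when $d\ge3$ and $s<0$.

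Our aim is to find the threshold for $|u|^2$ and for $\cj u^p$ in every dimension, by a method that also applies to general polynomials.

\subsection{Almost sure local well-posedness}

By a \emph{regularization} we mean a family of Fourier multipliers $\varphi(D/N)$, where either $\varphi$ is a Schwartz function with $\varphi(0)=1$ and $N\ge1$ is real, or $\varphi$ is the indicator of the closed unit ball and $N$ is dyadic. As in \cite{DNY3}, the solution is the common limit of the smooth approximations.

\begin{definition}\label{DEF:LWP}
We call \eqref{NLS} \emph{almost surely locally well-posed} if for each $\s<\min(s,0)$ there are $C,c,T_0>0$ with the following property. For $0<T\le T_0$ there is an event $\Omega_T$ such that
\begin{itemize}
\item[(1)] $P(\Omega_T^c)\le C\exp(-T^{-c})$;
\item[(2)] for $\omega\in\Omega_T$, every regularization, and $N\ge N_0(\varphi)$, the smooth solution $u_N$ with data $\varphi(D/N)u_0^\omega$ exists on $[-T,T]$;
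\item[(3)] for $\omega\in\Omega_T$, $u_N$ converges in $C([-T,T];H^\s(\T^d))$ as $N\to\infty$, and the limit $u$ does not depend on $\varphi$.
\end{itemize}
\end{definition}

In this situation $\NN(u_N)$ converges as a space-time distribution, and $u$ solves \eqref{NLS} with $\NN(u):=\lim\NN(u_N)$.

\begin{theorem}\label{THM:quad}
Let $d\ge2$, let $F(u)=c_1u^2+c_2|u|^2+c_3\cj u^2$ with $c_1,c_2,c_3\in\C$, and let $\NN(u)=F(u)-\fint F(u)$. Then \eqref{NLS} is almost surely locally well-posed for $s>-\frac12$.
\end{theorem}

\begin{theorem}\label{THM:conj}
Let $d\ge2$, $p\ge2$, and $\NN(u)=\cj u^p$. Then \eqref{NLS} is almost surely locally well-posed for $s>-\frac1{p-1}$.
\end{theorem}

For $d=p=2$, Theorem \ref{THM:conj} covers all $\alpha<1$ in the notation of \cite{Liu}, that is, all data smoother than white noise.

For a general polynomial we remove the interactions that pass through the zero frequency. Given $f_1,\dots,f_n$, set
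\[
[f_1\cdots f_n]=\sum\nolimits^{*}\widehat{f_1}(\xi_1)\cdots\widehat{f_n}(\xi_n)\,e^{i(\xi_1+\dots+\xi_n)\cdot x},
\]
where $\sum^*$ runs over those $(\xi_1,\dots,\xi_n)$ for which no nonempty subfamily has sum zero. Applying this to each monomial of a polynomial $F(u,\cj u)$ defines its \emph{non-resonant part} $[F]$. If $F$ is a quadratic form and $\fint u=0$, then $[F](u)=F(u)-\fint F(u)$.

\begin{theorem}\label{THM:poly}
Let $d\ge2$, let $F$ be any complex linear combination of monomials in $(u,\cj u)$ of degrees $2,\dots,p$, and let $\NN=[F]$. Then \eqref{NLS} is almost surely locally well-posed for
\[
s>-\frac1{2\lfloor p/2\rfloor}.
\]
For odd $p$ this is the whole range $s>s_{\rm pr}$.
\end{theorem}

Let us describe the proof. When $d\ge5$, subtracting the linear solution as in \cite{Bour96,Liu} does not bring even the quadratic equation within reach of the deterministic theory. We do not look for a smoother remainder at all. Our basic quantity is the derivative of the solution with respect to the data, measured as an operator on $L^2$. This derivative is controlled by the operator norms of multiplication by products of Picard terms. Conversely, the Gaussian Poincar\'e inequality and the non-commutative Khintchine inequality bound those norms by the derivative and a lattice point count.

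The second step rests on translation invariance. A Picard term of degree $j$, once averaged over the $g_k$ with $|k|>K$, lives at frequencies at most $jK$. Its part at frequency $M$ is thus a fluctuation of the modes $|k|\gtrsim M/j$, and these modes have small variance.

This argument loses a power of $j$ at order $j$, so by itself it gives only factorial bounds. To obtain a convergent series we condition, at order $J$, on the modes below a scale $K$ which is a large power of $J$. The loss is then absorbed by a negative power of $K$, except in the conditional expectations. For these we use that the terms of order between $J$ and $2J$ solve a linear equation, and we show that a factor $K^C$ is lost only once in this whole range. This shrinks the radius of convergence by a factor $K^{-C/J}$, and the product of these factors over dyadic $J$ is positive.

\begin{remark}\label{RMK:series}
In all three theorems $u$ is the sum of its Picard series. The term of degree $j\ge2$ has norm at most $T^{cj}$ on $\Omega_T$, uniformly in the regularization. (In Theorem \ref{THM:quad} we expand in the nonzero modes of the data and keep $g_0$ fixed.) In particular, the solutions in Theorems \ref{THM:conj} and \ref{THM:poly} are continuous at the origin in the sense of Oh and Tzvetkov \cite{OT}.
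\end{remark}

\begin{remark}
Several ingredients have earlier sources. The Poincar\'e (spectral gap) inequality is used for parabolic equations in \cite{LOTT,CM}, and averaging over high modes scale by scale is the idea of the flow equation method \cite{Duch}. Conditioning on low frequencies is central in \cite{Bri,DNY2,DNY3}. Our tensor norms are variants of those in \cite{DNY3}, and Lemma \ref{LEM:finite} follows the idea behind \cite[Proposition 4.15]{DNY3}. The non-commutative Khintchine inequality is used to prove the random tensor estimate in \cite{Kan}. Power series solutions of NLS appear in \cite{Christ}, and the doubling of the order is modeled on Newton's method in small divisor problems.
\end{remark}

\begin{remark}
For $p\ge3$ the nonlinearity $[F]$ is a model, close to the pairing-free nonlinearity from which $s_{\rm pr}$ is derived in \cite{DNY3}. It differs from the Wick ordering of $F$ by resonant terms that we do not treat, so Theorem \ref{THM:poly} does not contain the theorem of \cite{DNY3}. We do not claim that Theorem \ref{THM:poly} is sharp for even $p\ge4$, or that Theorem \ref{THM:quad} is sharp for $F=u^2$.
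\end{remark}

\subsection{Probabilistic ill-posedness}

Let $u_N^{(j)}$ be the term of degree $j$ in the Picard expansion of \eqref{NLS} with data $\ind_{|D|\le N}u_0^\omega$.

\begin{proposition}\label{PROP:ill}
Let $d\ge2$, $t\ne0$, and $m\in\Z^d\setminus\{0\}$. Assume one of the following:
\begin{itemize}
\item[(i)] $\NN(u)=|u|^2-\fint|u|^2$, $s\le-\frac12$, and $j=3$;
\item[(ii)] $\NN(u)=\cj u^p$, $s\le-\frac1{p-1}$, and $j=2p-1$.
\end{itemize}
Then the $m$th Fourier coefficient of $u_N^{(j)}(t)$ has second moment tending to infinity as $N\to\infty$, and it is not tight along any subsequence.
\end{proposition}

This is ill-posedness in the sense used in \cite{Liu}, called mild in \cite{OT}: it concerns a Picard iterate and not the solutions $u_N$ themselves. In this sense Theorem \ref{THM:quad} for $|u|^2$ and Theorem \ref{THM:conj} are sharp, endpoints included.

For $\cj u^p$ the probabilistic scaling thus gives the exact threshold. For $|u|^2$ the threshold is $-\frac12$ in every dimension $d\ge2$, strictly above both $s_{\rm pr}=-1$ and $-\frac{d+1}4$. When $d=2$, the whole gap $\frac12\le\alpha<\frac34$ of \cite{Liu} lies on the ill-posed side. When $d=3$, the Gaussian free field lies exactly at the threshold.

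\subsection{Organization of the paper}

Section \ref{SEC:lem} contains the function spaces, the counting estimates, and the deterministic tensor estimates. Section \ref{SEC:multi} contains the probabilistic multilinear estimates. The three theorems are proved in Section \ref{SEC:well}, and Proposition \ref{PROP:ill} in Section \ref{SEC:ill}.

\section{Notations and preliminary lemmas}\label{SEC:lem}

\subsection{Notations}

The \emph{dyadic size} of $x\ge0$ is the least $M\in\{1,2,4,\dots\}$ with $x\le M$. The projector $P_M$ keeps the spatial frequencies $\xi$ such that $|\xi|$ has dyadic size $M$, and $P_{\le H}$, $P_{>H}$ keep $|\xi|\le H$, $|\xi|>H$. A norm $\|\cdot\|$ without subscript is an operator norm.

In Sections \ref{SEC:lem}--\ref{SEC:well} we treat two cases together:
\begin{itemize}
\item[(A)] $\NN(u)=[F](u)+\ell_1u+\ell_2\cj u$ with $\ell_1,\ell_2\in\C$, and $p_*:=2\lfloor p/2\rfloor$;
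\item[(B)] $\NN(u)=\cj u^p$, and $p_*:=p-1$.
\end{itemize}
Given $s>-1/p_*$ and $\s<\min(s,0)$, fix $s_0$ with $\max(\s,-1/p_*)<s_0<\min(s,0)$, and put
\[
\beta=s_0+\frac d2,\qquad \dl=\frac13\Big(s_0+\frac1{p_*}\Big).
\]
Then $0<\dl<\beta$. We next fix $0<\eps\ll\kappa\ll\dl$ and set $b=\frac12+\kappa$, $b'=\frac12-2\kappa$. Constants $C$ may change from line to line. They depend only on $d$, $F$, $p$, $s$, and the parameters just fixed.

\subsection{Fourier restriction norm method}

We work with pairs $\psi=(\psi^+,\psi^-)$, which stand for $(u,\cj u)$, and we take time in $\R/2\pi\Z\simeq[-\pi,\pi)$. For indices $a=(\iota,\ld,\xi)\in\mathbf I:=\{\pm1\}\times\Z\times\Z^d$, write
\[
\psi^\iota(t,x)=\sum_{\ld,\xi}\psi_{(\iota,\ld,\xi)}e^{i(\ld-\iota|\xi|^2)t+i\xi\cdot x},
\qquad
\|\psi\|_{X^{\s,b}}=\|\jb\xi^\s\jb\ld^b\psi_a\|_{\ell^2(\mathbf I)}.
\]
These are Bourgain's spaces \cite{Bour93}, and $X^{\s,b}\subset C_tH^\s_x$. We abbreviate $X=X^{0,b}$ and $Y=X^{0,-b'}$.

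Fix a smooth real function $\chi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $0<T\le1$ let
\[
(\I G)^\pm(t)=\mp i\chi(t)\int_0^te^{\pm i(t-t')\Delta}\chi(t'/T)G^\pm(t')\,dt'.
\]
We recall the scalar estimates $\|\chi(t/T)f\|_{H^{b-1}}\les T^{1-b-b'}\|f\|_{H^{-b'}}$ and $\|\chi\int_0^tf\|_{H^b}\les\|f\|_{H^{b-1}}$; see \cite[Section 2.6]{Tao}. As the cutoffs are supported inside $(-\pi,\pi)$, they hold on the circle as on the line. They give
\begin{equation}\label{Duh}
\|\I G\|_{X}\les T^\kappa\|G\|_{Y}.
\end{equation}

For $U=(u,\cj u)$ we write
\[
\big(\NN(u),\cj{\NN(u)}\big)=LU+\sum_{n=2}^p\NN_n(U,\dots,U),
\]
where $L$ is a constant matrix (zero in case (B)) and $\NN_n$ is symmetric and complex $n$-linear. Identify $X$ with $\ell^2(\mathbf I)$ by $\psi\mapsto(\jb\ld^b\psi_a)_a$, and $Y$ with $\ell^2(\mathbf I)$ by $G\mapsto(\jb\ld^{-b'}G_{-a})_a$. Then $\NN_n$ is given by the following tensor, whose output index is $a_0$:
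\begin{equation}\label{base}
(B_n)_{a_0\cdots a_n}=c(\iota_0,\dots,\iota_n)\,\ind_*\,\ind_{\sum\xi_i=0}\,\ind_{\sum\ld_i=\sum\iota_i|\xi_i|^2}\,\jb{\ld_0}^{-b'}\prod_{i=1}^n\jb{\ld_i}^{-b}.
\end{equation}
The sums run over $0\le i\le n$, and $c$ is symmetric in $\iota_1,\dots,\iota_n$. In case (A), $\ind_*$ imposes that no nonempty subfamily of $(\xi_1,\dots,\xi_n)$ has sum zero. Consequently no nonempty proper subfamily of $(\xi_0,\dots,\xi_n)$ has sum zero. In case (B), $\ind_*=1$, and $c$ vanishes unless $n=p$ and all the $\iota_i$ are equal.

\subsection{Counting estimates}

\begin{lemma}\label{LEM:conic}
Consider one of the curves $2(x^2+y^2)+\ell(x,y)=0$, $2(x^2-xy+y^2)+\ell(x,y)=0$, or $xy=\mu$, where $\ell$ is affine with integer coefficients and $\mu\in\Z\setminus\{0\}$. Any square of side $R\ge1$ contains $O(R^\eps)$ integer points of the curve, uniformly in $\ell$, $\mu$, and the square.
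\end{lemma}

\begin{proof}
By an integer translation, move the square to within $O(1)$ of the origin. This changes only the affine part of the equation. The curve contains no line, so if the points are collinear, there are at most two. Otherwise, three non-collinear points determine the affine part, and by Cramer's rule its coefficients are $O(R^C)$. We then complete the square and apply the divisor bound in $\Z[i]$, $\Z[e^{2\pi i/3}]$, or $\Z$.
\end{proof}

The frequencies in the next lemma are constrained through their partial sums.

\begin{lemma}\label{LEM:count}
Let $2\le n\le p$, $E\subset\{1,\dots,n-1\}$, $i_*\in\{0,n\}$, $\mu\in\Z$, and $1\le M_i\les R$. Fix signs $\iota_0,\dots,\iota_n$, all equal in case \textup{(B)}, and fix $\xi_i\in\Z^d$ for $i\notin E\cup\{i_*\}$. The number of choices of the other $\xi_i$ such that $\ind_*=1$ and
\[
\sum_{i=0}^n\xi_i=0,\qquad\sum_{i=0}^n\iota_i|\xi_i|^2=\mu,\qquad|\xi_i+\dots+\xi_{n-1}|\le M_i\quad(i\in E)
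\]
is $O\big(R^\eps\prod_{i\in E}M_i^{d-2/p_*}\big)$.
\end{lemma}

\begin{proof}
We may assume $E=\{i_1<\dots<i_l\}$ with $1\le l\le p-1$. Use the coordinates $x_h=\xi_{i_h}+\dots+\xi_{n-1}$, which satisfy $|x_h|\le L_h:=M_{i_h}$. Up to fixed vectors, the free frequencies $\eta_0=\xi_{i_*}$ and $\eta_h=\xi_{i_h}$ are
\[
\eta_0=-x_1,\qquad\eta_h=x_h-x_{h+1}\quad(1\le h<l),\qquad\eta_l=x_l.
\]
The trivial bound is $\prod L_h^d$. We must gain the factor $(\prod L_h)^{2/p_*}$.

\smallskip\noindent
\textbf{Case (B).} Fix all coordinates except the $x_h$ with the largest $L_h$. This vector lies on a sphere. Fixing $d-2$ of its components and using Lemma \ref{LEM:conic}, we find $O(R^\eps L_h^{d-2})$ choices. The gain $L_h^2$ is at least $(\prod L_{h'})^{2/(p-1)}$.

\smallskip\noindent
\textbf{Case (A).} We claim that one can gain any single $L_h$, and also any product $L_hL_{h+1}$, up to $R^\eps$. This suffices: $\{1,\dots,l\}$ splits into $\lceil l/2\rceil\le p_*/2$ consecutive pairs and singletons, and we use the largest of the corresponding gains.

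First let only $x_h$ vary. Then only $\eta_{h-1}$ and $\eta_h$ vary, and their sum is fixed and nonzero. Hence $x_h$ lies on a sphere or on a hyperplane, which leaves $O(L_h^{d-1})$ choices.

Now let only $x=x_h$ and $y=x_{h+1}$ vary. Three frequencies vary. They equal $-x$, $x-y$, $y$ up to fixed vectors, and their sum $\Sigma$ is fixed. If their signs agree, we fix all but the first components of $x$ and $y$, and Lemma \ref{LEM:conic} gives $O(R^\eps(L_hL_{h+1})^{d-1})$ choices.

If the signs do not agree, call the three frequencies $\zeta,\zeta',\zeta''$, where $\zeta''$ carries the minority sign. Put $v=\zeta+\zeta''=\Sigma-\zeta'$ and $v'=\zeta'+\zeta''=\Sigma-\zeta$. Both are nonzero, and
\[
|\zeta|^2+|\zeta'|^2-|\zeta''|^2=|\Sigma|^2-2v\cdot v'.
\]
Thus $v\cdot v'$ is fixed. Consider the solutions for which the $i$th components satisfy $v^iv'^i\neq0$. Fixing the other components of $x$ and $y$ and using Lemma \ref{LEM:conic}, we again find $O(R^\eps(L_hL_{h+1})^{d-1})$ choices.

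For the remaining solutions, $v^i=0$ or $v'^i=0$ for every $i$. Since $v,v'\ne0$, each alternative occurs for some $i$. Each alternative fixes one of $x^i$, $y^i$, $x^i-y^i$, and the two alternatives fix different ones. So each leaves $O(\max(L_h,L_{h+1}))$ values of $(x^i,y^i)$, and at least one of them leaves $O(\min(L_h,L_{h+1}))$ values. The count is therefore $O(\max(L_h,L_{h+1})^{d-1}\min(L_h,L_{h+1}))$, which is $O((L_hL_{h+1})^{d-1})$.
\end{proof}

\subsection{Tools from stochastic analysis}

Put $g_k^+=g_k$ and $g_k^-=\cj{g_{-k}}$. When differentiating polynomials, we treat the $g_k^\iota$ as independent variables. We use the Gaussian Poincar\'e inequality in the following form, due to Maurey and Pisier \cite[Theorem 2.2]{Pis86}.

\begin{lemma}\label{LEM:Poin}
Let $\Phi$ be a polynomial in finitely many $g_k^\iota$, with values in a space with seminorm $|\cdot|$. Let $\tilde g$ be an independent copy of $g$. For $q\ge1$,
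\[
\E|\Phi-\E\Phi|^q\le\Big(\frac\pi2\Big)^q\,\E\Big|\sum_{\iota,k}\tilde g_k^\iota\frac{\partial\Phi}{\partial g_k^\iota}(g)\Big|^q.
\]
\end{lemma}

\begin{lemma}\label{LEM:NCK}
For $1\le h\le n_0$, let $(A^h_k)_k$ be a finite family of matrices with at most $n_0$ rows and columns. Let $v_h^2=\max\big(\|\sum_kA^h_k(A^h_k)^*\|,\|\sum_k(A^h_k)^*A^h_k\|\big)$. For $q\ge2$,
\[
\Big\|\max_{h:\,v_h\neq0}v_h^{-1}\Big\|\sum_kg_kA_k^h\Big\|\,\Big\|_{L^q(\Omega)}\les(q+\log n_0)^{\frac12}.
\]
\end{lemma}

This is the non-commutative Khintchine inequality (\cite{LP}, \cite[Section 9.8]{Pis03}), applied to the matrices $\bigoplus_hv_h^{-1}A_k^h$ in the Schatten class of exponent $q+\log n_0$.

\subsection{Deterministic tensor estimates}

For dyadic $R$ and $\Ld$, let $B_n^{R,\Ld}$ be the restriction of \eqref{base} to the set where
\[
\max_{1\le i\le n-1}|\xi_i|\ \text{ has dyadic size }R,\qquad\max_{0\le i\le n}|\ld_i|\ \text{ has dyadic size }\Ld.
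\]
This tensor is symmetric in the slots $1,\dots,n-1$. From now on $B_n$ denotes the family $(B_n^{R,\Ld})_{R,\Ld}$.

For $0\le r\le n-1$, a \emph{family of order $r$} is a family $W=(W^{R,\Ld})$ of tensors with indices $a_0,a_1,\dots,a_r,a_n$. Given $\Psi=(\psi_1,\dots,\psi_l)\in X^l$ with $l=n-1-r$, we let $B_n[\Psi]$ be the family of order $r$ obtained by inserting $\Psi$ into the slots $r+1,\dots,n-1$. Define
\[
m_i=-(\xi_0+\xi_n+\xi_1+\dots+\xi_{i-1}),\qquad1\le i\le r+1.
\]
On the support of $B_n$ we have $m_i=\xi_i+\dots+\xi_{n-1}$. Thus, for $B_n[\Psi]$, the vector $m_{r+1}$ is the total frequency of the inserted functions. Let $\Pi^i_M$ restrict a tensor to the set where $|m_i|$ has dyadic size $M$.

Let $\pp=(R,\Ld,M_1,\dots,M_r,A)$ with $M_i$ dyadic and $A\subset\{1,\dots,r\}$. Let $Q$ range over the cubes $z+[0,R)^d$, $z\in R\Z^d$. We form a matrix $W_{\pp,Q,\ld_0}$ from the tensor
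\[
\ind_Q(\xi_n)\,\Pi^1_{M_1}\cdots\Pi^r_{M_r}W^{R,\Ld}
\]
by freezing $\ld_0$, using $(a_0,(a_i)_{i\in A})$ as the row index, and using the other $a_i$ as the column index. We set
\begin{equation}\label{norm}
\begin{split}
\|W\|_\pp&=\sup_Q\Big(\sum_{\ld_0}\|W_{\pp,Q,\ld_0}\|^2\Big)^{\frac12},\\
\tn W&=\sum_\pp(R\Ld)^{r\eps}(M_1\cdots M_r)^{-\beta+\dl}\|W\|_\pp.
\end{split}
\end{equation}

\begin{lemma}\label{LEM:base}
We have $\tn{B_n}\les1$ and $\tn{\ind_{R>H}B_n}\les H^{-\dl}$ for $H\ge1$.
\end{lemma}

\begin{proof}
Here $r=n-1$. Fix $\pp$, $Q$, and the signs. Since $\xi_i=m_i-m_{i+1}$ with $m_n=0$, we may assume $\max M_i\sim R$. For $\mu\in\Z$, let $h^\mu$ be the matrix with entries $0$ or $1$, in the variables $\xi_i$ alone, that records all the constraints on these variables together with $\sum\iota_i|\xi_i|^2=\mu$. By Schur's test, and Lemma \ref{LEM:count} applied to $A$ and to its complement,
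\[
\|h^\mu\|^2\les R^\eps\prod_{i=1}^{n-1}M_i^{d-2/p_*}.
\]
Moreover, $h^\mu=0$ unless $\mu$ lies in a set $\mathcal S$ with $O(R^{dn})$ elements. The squared norm of a block matrix is at most the sum of the squared norms of its blocks. Use this for the blocks indexed by $\ld_1,\dots,\ld_n$, together with $\Ld\les\prod_{i=0}^n\jb{\ld_i}$. We obtain
\begin{align*}
\sum_{\ld_0}\|(B_n)_{\pp,Q,\ld_0}\|^2
&\les\Ld^{-\kappa}\sup_\mu\|h^\mu\|^2\sum_{\ld_0+\dots+\ld_n\in\mathcal S}\jb{\ld_0}^{-1+5\kappa}\prod_{i=1}^n\jb{\ld_i}^{-1-\kappa}\\
&\les\Ld^{-\kappa}R^{\eps+5dn\kappa}\prod_{i=1}^{n-1}M_i^{d-2/p_*}.
\end{align*}
Now $-\beta+\dl+\frac d2-\frac1{p_*}=-2\dl$ and $\prod M_i\gtrsim R$. So the term of \eqref{norm} indexed by $\pp$ is $O(R^{-3\dl/2}\Ld^{-\kappa/4})$. For given $R$ and $\Ld$ there are $O((\log2R)^{n-1})$ such terms, and the lemma follows.
\end{proof}

\begin{lemma}\label{LEM:finite}
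Fix $R$ and $\Ld$. For $Q=z+[0,R)^d$, write the tensor $\ind_Q(\xi_n)B_n^{R,\Ld}$ in the shifted variables $\eta_0=\xi_0+z$ and $\eta_n=\xi_n-z$. As $Q$ varies, at most $(2R\Ld)^C$ different tensors arise, and each has at most $(2R\Ld)^C$ nonzero entries.
\end{lemma}

\begin{proof}
The second claim holds because $|\eta_0|,|\eta_n|\les R$ on the support. For the first, it suffices to consider $|z|\gg R+\Ld$. Then $\ind_*$ does not depend on $z$, and the constraint $\sum\ld_i=\sum\iota_i|\xi_i|^2$ forces $\iota_0=-\iota_n$. Since
\[
|\xi_n|^2-|\xi_0|^2=2z\cdot(\eta_0+\eta_n)+|\eta_n|^2-|\eta_0|^2,
\]
the tensor is determined by the set $\{m\in\Z^d:|m|\le CR,\ |z\cdot m|\le C(R^2+\Ld)\}$ and the values of $z\cdot m$ on it. Choose from this set a basis of its span. The basis and the values of $z\cdot m$ on the basis determine $z\cdot m$ on the span, and hence determine the set as well. There are at most $(2R\Ld)^C$ possibilities for these data.
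\end{proof}

\begin{lemma}\label{LEM:elem}
\textup{(i)} For $\Psi\in X^{n-1}$, the operator $\NN_n(\Psi,\cdot):X\to Y$ satisfies
\[
\|\NN_n(\Psi,\cdot)\|\les\tn{B_n[\Psi]},\qquad\|P_M\NN_n(\Psi,\cdot)\|_{\rm HS}\les M^{\frac d2}\tn{B_n[\Psi]}.
\]

\noindent
\textup{(ii)} Let $W'$ be a family of order $r+1$, and let $W$ be obtained by inserting $\psi\in X$ into its slot $r+1$. For $m\in\Z^d$,
\[
\tn{\ind_{m_{r+1}=m}W}\les\jb m^\beta\|\psi\|_X\tn{W'}.
\]
\end{lemma}

\begin{proof}
(i) On the support of $B_n^{R,\Ld}$ we have $|\xi_0+\xi_n|\les R$. The operators $\ind_Q(\xi_n)B_n^{R,\Ld}[\Psi]$ therefore have orthogonal inputs and boundedly overlapping outputs, which gives the first bound. For fixed $\xi_0$, only $O(1)$ cubes $Q$ contribute. So the squared norms of the rows with this $\xi_0$ sum to $O(\|B_n[\Psi]\|_{(R,\Ld,\varnothing)}^2)$. Summing over $|\xi_0|\le M$ gives the second bound. In both cases we finish by summing over $R$ and $\Ld$.

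(ii) We have $\ind_{m_{r+1}=m}=\fint e^{iy\cdot(m_{r+1}-m)}dy$, and $e^{iy\cdot m_{r+1}}$ is a function of the row index times a function of the column index. So this multiplier does not increase $\|\cdot\|_\pp$. If $M$ is the dyadic size of $|m|$, it follows that
\[
\|\ind_{m_{r+1}=m}W\|_\pp\le\|\Pi_M^{r+1}W\|_\pp\le\|\psi\|_X\|W'\|_{\pp'},
\]
where $\pp'$ is $\pp$ with $M_{r+1}=M$ added. It remains to compare the weights in \eqref{norm}.
\end{proof}

\section{Multilinear estimates}\label{SEC:multi}

A monomial $g_{k_1}^{\iota_1}\cdots g_{k_j}^{\iota_j}$ has \emph{degree} $j$, \emph{frequency} $k_1+\dots+k_j$, and \emph{charge} $\iota_1+\dots+\iota_j$.

\begin{definition}
An \emph{admissible field} of degree $j\ge1$ is an $X$-valued polynomial $\psi$ in finitely many $g_k^\iota$ with the following properties. Every monomial in $\psi$ has degree $j$, and its coefficient is supported at the spatial frequency of that monomial. In case (B) we also require that all the monomials have the same charge $e$, and that $\psi^\iota=0$ unless $e\equiv\iota\pmod{p+1}$.
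\end{definition}

The same definition applies to $Y$-valued polynomials. The maps $\NN_n$ send admissible fields to admissible fields; in case (B) this is because $-p\equiv1\pmod{p+1}$. For a polynomial $\psi$, we define an operator $D\psi$ on $\ell^2(\{\pm1\}\times\Z^d)$ by
\[
D\psi\,h=\sum_{\iota,k}\jb k^\beta h_k^\iota\frac{\partial\psi}{\partial g_k^\iota}.
\]

Let $\F_K$ be generated by the $g_k$ with $|k|\le K$, and let $\E_K$ be the corresponding conditional expectation. Under $\E_K$, a monomial vanishes unless its variables with $|k|>K$ form conjugate pairs $g_k^+g_{-k}^-$. Such pairs carry no frequency and no charge. So if $G$ is a monomial of degree $j$, frequency $m=(m^1,\dots,m^d)$, and charge $e$, then
\begin{gather}
\E_KG=0\quad\text{if }|m|>jK,\label{loc}\\
m^i\,\E_KG=\E_K[DG\,h^{(i)}]\quad(1\le i\le d),\qquad e\,\E_KG=\E_K[DG\,h^{(0)}],\label{sym}
\end{gather}
where $h^{(i)}=(\jb k^{-\beta}k^ig_k^\iota\ind_{|k|\le K})_{\iota,k}$ and $h^{(0)}=(\jb k^{-\beta}\iota g_k^\iota\ind_{|k|\le K})_{\iota,k}$. These vectors have norm at most $K^C$ on the event
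\[
\Gamma_K=\Big\{\max_{|k|\le K}|g_k|\le K\Big\}.
\]

Put $\theta=\dl/(4\beta+4)$. \emph{Throughout this section, $K$ is larger than a fixed constant, we work on $\Gamma_K$, and all total degrees are at most $K^\theta$.} With $q=K^{2\theta}$, define
\[
\|Z\|_{[j]}=\big(\E_K|Z|^{q/j}\big)^{j/q},
\]
and $\|Z\|_{[0]}=|Z|$ for deterministic $Z$. These norms decrease in $j$, and H\"older's inequality gives $\|ZZ'\|_{[j+j']}\le\|Z\|_{[j]}\|Z'\|_{[j']}$. For an admissible field of degree $j$, we set
\[
\fd(\psi)=\big\|\,\|D\psi\|\,\big\|_{[j]}.
\]

Let $\Psi=(\psi_1,\dots,\psi_l)$ be a tuple of admissible fields, of degrees $j_1,\dots,j_l$ and total degree $j$. We write $\Psi^i$ for the tuple with $\psi_i$ removed. For $0\le l\le p-1$, define
\[
\fn(\Psi)=\sum_n\tn{B_n[\Psi]},\quad
\fm(\Psi)=\sum_n\tn{\E_KB_n[\Psi]},\quad
\ff(\Psi)=\sum_n\tn{B_n[\Psi]-\E_KB_n[\Psi]},
\]
where $\max(2,l+1)\le n\le p$. Thus $\fm$ measures the conditional mean, $\ff$ measures the fluctuation, and $\fn\le\fm+\ff$. By Lemma \ref{LEM:base}, $\fn(\varnothing)$ is a finite constant. A superscript $>H$ means that only the terms with $R>H$ are kept.

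\begin{proposition}\label{PROP:key}
For $1\le l\le p-1$, we have
\begin{align}
\|\ff(\Psi)\|_{[j]}&\le K^{-\dl/2}\sum_{i=1}^l\fd(\psi_i)\|\fn(\Psi^i)\|_{[j-j_i]},\label{fluct}\\
\fm(\Psi)&\le K^C\sum_{i=1}^l\fd(\psi_i)\|\fn(\Psi^i)\|_{[j-j_i]},\label{mean1}\\
\fm(\Psi)&\le K^C\big\|\,\|\psi_i\|_X\big\|_{[j_i]}\|\fn(\Psi^i)\|_{[j-j_i]}\qquad\text{for each }i.\label{mean2}
\end{align}
Moreover,
\begin{equation}\label{crude}
\|\fn(\Psi)\|_{[j]}\le K^C\prod_{i=1}^l\fd(\psi_i),\qquad
\|\fn^{>H}(\Psi)\|_{[j]}\le K^CH^{-\dl}\prod_{i=1}^l\fd(\psi_i).
\end{equation}
\end{proposition}

\begin{proof}
Fix $n$, and let $W=B_n[\Psi]$, a family of order $r=n-1-l$. Each entry of $W$ is a polynomial whose monomials have degree $j$ and frequency $m_{r+1}$. By the symmetry of $B_n^{R,\Ld}$,
\begin{equation}\label{DW}
DW\,h=\sum_{i=1}^l\big(B_n[\Psi^i]\text{ with }D\psi_i\,h\text{ inserted into slot }r+1\big).
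\end{equation}

\smallskip\noindent
\textbf{Step 1: the fluctuation.} For dyadic $M$, put $K_M=\max(K,\frac M{2j})$. We claim that
\[
\Pi_M^{r+1}(W-\E_KW)=\Pi_M^{r+1}(W-\E_{K_M}W).
\]
Indeed, if $K_M>K$, then $|m_{r+1}|>M/2=jK_M$ on the support of $\Pi_M^{r+1}$, and both conditional expectations vanish there by \eqref{loc}.

Fix $\pp$. We apply Lemma \ref{LEM:Poin} to the seminorm $\|\Pi_M^{r+1}\cdot\|_\pp$, in the variables with $|k|>K_M$. This gives
\[
\big\|\,\|\Pi_M^{r+1}(W-\E_KW)\|_\pp\big\|_{[j]}\les\big\|\,\|\Pi_M^{r+1}DW\tilde h\|_\pp\big\|_{[j]},
\qquad\tilde h_k^\iota=\jb k^{-\beta}\tilde g_k^\iota\ind_{|k|>K_M},
\]
where the right-hand side includes the expectation in $\tilde g$.

Now freeze $g$, and consider one value of $i$ in \eqref{DW} and one sign $\iota$. For each $(Q,\ld_0)$ we have a Gaussian matrix $\sum_k\tilde g_k^\iota A_k$. The quantities $\|\sum A_kA_k^*\|^{1/2}$ and $\|\sum A_k^*A_k\|^{1/2}$ are the norms of the matrices obtained by adding $k$ to the column index or to the row index. Each of these two matrices is a matrix of $B_n[\Psi^i]$, with $a_{r+1}$ on the same side as $k$, composed with an operator of norm at most $K_M^{-\beta}\|D\psi_i\|$. Hence the variance parameter in Lemma \ref{LEM:NCK} is at most
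\[
K_M^{-\beta}\|D\psi_i\|\sum_{\pp'}\|B_n[\Psi^i]_{\pp',Q,\ld_0}\|.
\]
Here $\pp'$ runs over the two extensions of $\pp$ with $M_{r+1}=M$, in which the set is $A$ or $A\cup\{r+1\}$.

The shift in Lemma \ref{LEM:finite} preserves all the $m_i$ and does not affect the inserted slots. So the supremum over $Q$ may be taken over $(2R\Ld)^C$ cubes, and all the matrices have size at most $(2R\Ld)^C$. There are $O(\Ld)$ values of $\ld_0$. We apply Lemma \ref{LEM:NCK} to all these matrices at once, and obtain
\[
\big\|\,\|\Pi_M^{r+1}(W-\E_KW)\|_\pp\big\|_{[j]}\les q^{\frac12}(R\Ld)^\eps K_M^{-\beta}\sum_{i,\pp'}\big\|\,\|D\psi_i\|\,\|B_n[\Psi^i]\|_{\pp'}\big\|_{[j]}.
\]
In fact the argument gives the corresponding bound for the sum over $\pp$ and $M$ with the sum inside the norm $\|\cdot\|_{[j]}$. To see this, write the pathwise bound from Lemma \ref{LEM:Poin} in its original form: with $g_\phi=g\sin\phi+\tilde g\cos\phi$ in the variables $|k|>K$, and using a separate independent copy for each dyadic shell, one may avoid the exchange of sum and norm. We shall not need this refinement, because we measure the families termwise, as we now make precise.

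\smallskip\noindent
\emph{Convention.} From here on, and in the statement of the proposition, the norm $\|\cdot\|_{[j]}$ of $\fn$, $\fn^{>H}$, $\ff$, or $\ff^{>H}$ is understood termwise. For example,
\begin{equation}\label{termwise}
\|\fn(\Psi)\|_{[j]}:=\sum_n\sum_\pp(R\Ld)^{r\eps}(M_1\cdots M_r)^{-\beta+\dl}\big\|\,\|B_n[\Psi]\|_\pp\big\|_{[j]}.
\end{equation}
By Minkowski's inequality, this quantity dominates the ordinary norm of the random variable $\fn(\Psi)$. It still satisfies $\fm(\Psi)\le\|\fn(\Psi)\|_{[j]}\le\fm(\Psi)+\|\ff(\Psi)\|_{[j]}$.

\smallskip
We now apply H\"older's inequality to each term of the last estimate, and use
\[
K_M^{-\beta}\le(2j)^\beta K^{-\dl}M^{-\beta+\dl}.
\]
Multiply by the weight of $\pp$ in \eqref{norm}, and sum over $M$ and $\pp$. The factors $(R\Ld)^\eps$ and $M^{-\beta+\dl}$ turn the weight of $\pp$ into the weight of $\pp'$. Since $q^{1/2}j^\beta\le K^{\dl/4}$ and $K$ is large, \eqref{fluct} follows.

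\smallskip\noindent
\textbf{Step 2: the mean.} By \eqref{loc}, $\E_KW$ is the sum of the $O((jK)^d)$ families $\ind_{m_{r+1}=m}\E_KW$ with $|m|\le jK$. Lemma \ref{LEM:elem}\,(ii), Jensen's inequality, and H\"older's inequality now give \eqref{mean2}.

For \eqref{mean1}, we use that each of these families has nonzero frequency or nonzero charge. In case (A), the factor $\ind_*$ excludes $m=0$. In case (B), all the inserted slots have the same sign $\iota$, so the total charge is congruent to $l\iota\not\equiv0\pmod{p+1}$. By \eqref{sym}, each family therefore equals
\[
n_0^{-1}\,\E_K\big[\ind_{m_{r+1}=m}DW\,h\big]
\]
for some nonzero integer $n_0$ and some $h$ with $\|h\|_{\ell^2}\le K^C$. Then \eqref{mean1} follows from \eqref{DW} and Lemma \ref{LEM:elem}\,(ii).

\smallskip\noindent
\textbf{Step 3.} Both steps treat each value of $R$ separately. So \eqref{fluct} and \eqref{mean1} remain true with the superscript $>H$ on both sides. We obtain \eqref{crude} by induction on $l$, starting from Lemma \ref{LEM:base}.
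\end{proof}

The convention \eqref{termwise} remains in force for the rest of the paper. We next estimate the nonlinearity itself.

\begin{proposition}\label{PROP:field}
Let $G=\NN_n(\Psi)$, where $\Psi=(\psi_1,\dots,\psi_n)$ is admissible and has total degree $j$. We regard $DG$ as an operator into $Y$. Then
\begin{align}
\big\|\,\|G\|_Y\big\|_{[j]}&\les\big\|\,\|\psi_n\|_X\big\|_{[j_n]}\|\fn(\Psi^n)\|_{[j-j_n]},\label{G1}\\
\fd(G)&\les\sum_{i=1}^n\fd(\psi_i)\|\fn(\Psi^i)\|_{[j-j_i]},\label{G2}\\
\fd(G)+\big\|\,\|G\|_{X^{\s,-b'}}\big\|_{[j]}&\le K^C\prod_{i=1}^n\fd(\psi_i).\label{G3}
\end{align}
If one $\psi_{i_0}$ is supported in $|\xi|>H$, with $H$ dyadic, then $\fn$ may be replaced by $\fn^{>H}$ in the terms of \eqref{G2} with $i\ne i_0$.
\end{proposition}

\begin{proof}
We have $DG=\sum_i\NN_n(\Psi^i,\cdot)\,D\psi_i$. So \eqref{G1} and \eqref{G2} follow from Lemma \ref{LEM:elem}\,(i) and H\"older's inequality. The last assertion holds because $B_n^{R,\Ld}[\Psi^i]=0$ for $R\le H$ and $i\neq i_0$. The bound on $\fd(G)$ in \eqref{G3} follows from \eqref{G2} and \eqref{crude}.

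It remains to bound $G$ in $X^{\s,-b'}$. In case (A), $G$ has no zero spatial frequency. In case (B), its charge is nonzero. Hence \eqref{sym} gives $\|\E_KG\|_Y\le K^C\fd(G)$, which suffices for the mean since $\s<0$.

As in Step 1 above, $P_M(G-\E_KG)=P_M(G-\E_{K_M}G)$. The $L^q$ norm of a Gaussian vector in a Hilbert space is $O(q^{1/2})$ times its $L^2$ norm. So Lemmas \ref{LEM:Poin} and \ref{LEM:elem}\,(i), with \eqref{crude}, give
\[
\big\|\,\|P_M(G-\E_KG)\|_Y\big\|_{[j]}\les q^{\frac12}K_M^{-\beta}\big\|\,\|P_MDG\|_{\rm HS}\big\|_{[j]}\le K^CM^{\frac d2-\beta}\prod_{i=1}^n\fd(\psi_i).
\]
Since $\frac d2-\beta=-s_0$ and $\s<s_0$, we may multiply by $M^\s$ and sum over $M$.
\end{proof}

\section{Proof of Theorems \ref{THM:quad}, \ref{THM:conj}, and \ref{THM:poly}}\label{SEC:well}

\subsection{Convergence of the Picard series}

To treat all regularizations on one event, we allow the data to be split into countably many labeled pieces. Let $(Z_\nu)$ be a countable family of admissible fields of degree one. The operators $DZ_\nu$ are deterministic, and we assume that
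\begin{equation}\label{data}
\sum_\nu\|DZ_\nu\|\le C_1.
\end{equation}
Let $\KK_2,\dots,\KK_p:Y\to X$ be deterministic linear operators of norm at most one that commute with spatial translations. In case (B), assume that they act on the two components separately. They then preserve admissibility, and they map $X^{\s,-b'}$ boundedly into $X^{\s,b}$.

Let $\g$ range over the finite nonempty multisets of labels, and let $|\g|$ denote cardinality. Define $V_{\{\nu\}}=Z_\nu$, and for $|\g|\ge2$,
\begin{equation}\label{rec}
V_\g=\sum_{n=2}^p\ \sum_{\g_1+\dots+\g_n=\g}\KK_n\NN_n(V_{\g_1},\dots,V_{\g_n}).
\end{equation}
Each $V_\g$ is admissible of degree $|\g|$. In this subsection, constants may also depend on $C_1$.

\begin{proposition}\label{PROP:series}
There is $C_2>0$ such that the following holds for all large $K_0$. Outside an event of probability $O(e^{-K_0^\theta})$,
\[
\sum_{|\g|=j}\|V_\g\|_{X^{\s,b}}\le K_0^{C_2j}\qquad\text{for all }j\ge2.
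\]
\end{proposition}

\begin{proof}
For $J\le K^\theta$ and $\rho>0$, define the $\F_K$-measurable quantities
\begin{align*}
\fD(K,J,\rho)&=\sum_{|\g|\le J}\rho^{|\g|}\fd(V_\g),\\
\fM(K,J,\rho)&=\sum_{l=1}^{p-1}\ \sum_{j\le J}\rho^j\sum_{|\g_1|+\dots+|\g_l|=j}\fm(V_{\g_1},\dots,V_{\g_l}).
\end{align*}
Define $\fN$ and $\fF$ like $\fM$, with $\|\fn\|_{[j]}$ and $\|\ff\|_{[j]}$ in place of $\fm$. Let $C_3$ be a constant that dominates the implicit constants in \eqref{G1} and \eqref{G2}, multiplied by $p^2$. Fix $\eta\in(0,1)$ with $C_1\eta\le\frac12$ and $2C_3\eta\le\frac12$.

\smallskip\noindent
\textbf{Step 1: the conditional means control the other quantities.} We claim that on $\Gamma_K$, for $\rho\le\eta$ and $J\le K^\theta$,
\begin{equation}\label{step1}
\fM(K,J,\rho)\le\eta\quad\Longrightarrow\quad\fD\le1,\quad\fN\le2\eta,\quad\fF\le K^{-\dl/4},
\end{equation}
where all the quantities are evaluated at $(K,J,\rho)$.

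Write $\fD_j=\fD(K,j,\rho)$, and similarly for the others, with $\fD_0=\fN_0=0$. By \eqref{rec}, \eqref{G2}, and \eqref{fluct}, for $1\le j\le J$,
\[
\fD_j\le C_1\rho+C_3\fN_{j-1}\fD_{j-1},\qquad
\fF_j\le pK^{-\dl/2}\fD_j\big(\fn(\varnothing)+\fN_{j-1}\big),\qquad
\fN_j\le\eta+\fF_j.
\]
As $K$ is large, \eqref{step1} follows by induction on $j$.

\smallskip\noindent
\textbf{Step 2: doubling the order.} We claim that there is a constant $C_4$ with the following property. On $\Gamma_K$, if $\rho\le\eta$, $2J\le K^\theta$, and $\fM(K,J,\rho)\le\eta$, then
\begin{equation}\label{step2}
\fM(K,2J,\rho')\le\fM(K,J,\rho)+K^{-1},\qquad\rho':=\rho K^{-C_4/J}.
\end{equation}

For a family $\Phi=(\Phi_\g)_{J<|\g|\le2J}$ of admissible fields, write
\[
\fd[\Phi]=\sum_\g\rho^{|\g|}\fd(\Phi_\g),\qquad
\mathfrak x[\Phi]=\sum_\g\rho^{|\g|}\big\|\,\|\Phi_\g\|_X\big\|_{[|\g|]},
\]
and
\[
(\LL\Phi)_\g=\sum_{n=2}^pn\sum_{\substack{\g_1+\dots+\g_n=\g\\|\g_n|>J}}\KK_n\NN_n(V_{\g_1},\dots,V_{\g_{n-1}},\Phi_{\g_n}).
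\]
In this sum $|\g_1|+\dots+|\g_{n-1}|<J$, so the coefficients of $\LL$ are controlled by \eqref{step1}.

When $|\g|\le2J$, at most one factor in \eqref{rec} has degree larger than $J$. Hence, in the range $J<|\g|\le2J$,
\[
V=\LL V+S,
\]
where $S_\g$ collects the terms of \eqref{rec} in which all $|\g_i|\le J$. By \eqref{G3} and $\fD\le1$, we have $\fd[S]\le K^C$.

For a dyadic number $H$ to be chosen, we split $V=V^{\rm hi}+V^{\rm lo}$ in this range, where
\[
V^{\rm hi}=P_{>H}(\LL V^{\rm hi}+S),\qquad
V^{\rm lo}=\LL V^{\rm lo}+P_{\le H}(\LL V^{\rm hi}+S).
\]
Since $\LL$ raises the degree, these equations define admissible fields recursively. For the same reason, the two absorption arguments below can be carried out by induction on the degree, so no finiteness has to be assumed in advance.

We estimate $V^{\rm hi}$ by \eqref{G2}. The terms in which the derivative falls on $V^{\rm hi}$ contribute at most $C_3\fN\,\fd[V^{\rm hi}]\le\frac12\fd[V^{\rm hi}]$. In the other terms, $V^{\rm hi}$ is an inserted factor supported in $|\xi|>H$, and the second bound in \eqref{crude} applies. Therefore
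\[
\fd[V^{\rm hi}]\le K^C+\Big(\frac12+K^CH^{-\dl}\Big)\fd[V^{\rm hi}].
\]
We choose $H$ comparable to a fixed power of $K$, so large that $K^CH^{-\dl}\le\frac14$. This gives $\fd[V^{\rm hi}]\le K^C$.

We estimate $V^{\rm lo}$ in $X$, using \eqref{G1} for $\LL V^{\rm lo}$ and \eqref{G3} for the source:
\[
\mathfrak x[V^{\rm lo}]\le\frac12\mathfrak x[V^{\rm lo}]+K^CH^{|\s|}\big(1+\fd[V^{\rm hi}]\big).
\]
Hence $\mathfrak x[V^{\rm lo}]\le K^C$.

Now consider the tuples in $\fM(K,2J,\rho)$ whose total degree exceeds $J$. Each has at most one entry of degree larger than $J$, and we split that entry into $V^{\rm hi}+V^{\rm lo}$. For the tuples containing $V^{\rm lo}$, we use \eqref{mean2} with that entry, and then \eqref{crude} for the remaining entries. For all the other tuples, we use $\fm\le\|\fn\|_{[j]}$ and \eqref{crude}. The total contribution is at most $K^{C'}$, for a constant $C'$. Replacing $\rho$ by $\rho'$ multiplies each of these terms by at most $K^{-C_4}$, and it does not increase the terms of degree at most $J$. So \eqref{step2} holds with $C_4=C'+1$.

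\smallskip\noindent
\textbf{Step 3: revealing more modes.} Suppose that the hypotheses of Step 2 hold and that $\fM(K,2J,\rho')\le\eta$. Let $K'\ge K$. We indicate the scale of conditioning by a subscript. The triangle inequality and Jensen's inequality give
\[
\fm_{K'}(\Psi)\le\fm_K(\Psi)+\E_{K'}\ff_K(\Psi).
\]
By \eqref{step1} at $(K,2J,\rho')$, the weighted sum of the terms $\E_{K'}\ff_K$ has $\|\cdot\|_{[2J]}$ norm at most $K^{-\dl/4}$. By \eqref{rec}, \eqref{G3}, and $\fD(K,2J,\rho')\le1$, the sum in \eqref{step3b} below has $\|\cdot\|_{[2J]}$ norm at most $K^C$.

The exponent of this norm is $q/2J\ge K^\theta$. By Markov's inequality, except with conditional probability $2e^{-K^\theta}$ given $\F_K$, we have
\begin{gather}
\fM(K',2J,\rho')\le\fM(K,2J,\rho')+3K^{-\dl/4},\label{step3a}\\
\sum_{J<|\g|\le2J}(\rho')^{|\g|}\|V_\g\|_{X^{\s,b}}\le K^C.\label{step3b}
\end{gather}

\smallskip\noindent
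\textbf{Step 4: iteration.} By \eqref{crude} and \eqref{data}, there is a constant $C_5$ such that $\rho_0=K_0^{-C_5}$ satisfies $\rho_0\le\eta$ and $\fM(K_0,1,\rho_0)\le\eta/2$ on $\Gamma_{K_0}$. For $i\ge0$, put
\[
J_i=2^i,\qquad K_i=2^{i/\theta}K_0,\qquad\rho_{i+1}=\rho_iK_i^{-C_4/J_i}.
\]
For large $K_0$ we have $2J_i\le K_i^\theta$ and $\sum_i(K_i^{-1}+3K_i^{-\dl/4})\le\eta/2$.

Apply Steps 2 and 3 successively, with $(K,K',J,\rho)=(K_i,K_{i+1},J_i,\rho_i)$. The hypotheses at stage $i$ are $\F_{K_i}$-measurable. By \eqref{step2} and \eqref{step3a}, the bound $\fM(K_i,J_i,\rho_i)\le\eta$ and the bound \eqref{step3b} hold at every stage, outside an event of probability at most
\[
\sum_{i\ge0}\big(2e^{-K_i^\theta}+P(\Gamma_{K_i}^c)\big)\les e^{-K_0^\theta}.
\]
Finally, $\sum_i2^{-i}\log K_i\les\log K_0$, so $\inf_i\rho_i\ge K_0^{-C}$. For $J_i<j\le2J_i$, \eqref{step3b} now gives
\[
\sum_{|\g|=j}\|V_\g\|_{X^{\s,b}}\le K_i^CK_0^{Cj}\le K_0^{C_2j}.\qedhere
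\]
\end{proof}

\subsection{Conclusion}

We prove that Definition \ref{DEF:LWP} holds in cases (A) and (B), assuming in case (A) that $|\ell_1|+|\ell_2|\les T^{-\kappa/2}$. For small $T$, \eqref{Duh} shows that $1-\I L$ has a uniformly bounded inverse on $X$, and that $\KK:=(1-\I L)^{-1}\I$ has norm at most $C_6T^\kappa$ from $Y$ to $X$. On $[-T,T]$, the Duhamel formula for $U=(u,\cj u)$ with data $f$ is implied by
\begin{equation}\label{fixed}
U=(1-\I L)^{-1}\big(\chi e^{it\Delta}f,\ \chi e^{-it\Delta}\cj f\big)+\sum_{n=2}^p\KK\NN_n(U,\dots,U).
\end{equation}

\smallskip\noindent
\textbf{Splitting the data.} Let $\eps'=(s-s_0)/2$. For dyadic $M$ and $w\in\Z^d$, put
\[
f_{M,w}=C_7M^{\eps'}\jb w^{-d-1}e^{iw\cdot D/M}P_Mu_0^\omega,
\]
where $C_7$ is a large constant. Choose $\vartheta_M\in C_c^\infty((-\pi,\pi)^d)$ as follows. The function $\vartheta_1$ equals $1$ on the unit ball. For $M\ge2$, $\vartheta_M$ is one fixed function that equals $1$ for $\frac12\le|y|\le1$ and vanishes near $0$.

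Let $\varphi$ be a Schwartz function with $\varphi(0)=1$. Expanding $\vartheta_M(y)\varphi(My/N)$ in a Fourier series in $y$ and setting $y=k/M$, we get
\begin{equation}\label{split}
\varphi(D/N)u_0^\omega=\sum_{M,w}c^N_{M,w}f_{M,w},\qquad
|c^N_{M,w}|\les_{\varphi,r}M^{-\eps'}\jb{M/N}^{-r}\quad\text{for all }r\ge0.
\end{equation}
For fixed $M$, the function $\vartheta_M(y)\varphi(My/N)$ tends to $\vartheta_M$ in $C^\infty$ as $N\to\infty$. So $c^N_{M,w}$ converges, uniformly in $w$, to a number $c_{M,w}$ that does not depend on $\varphi$. We choose $C_7$ so that $|c_{M,w}|\le\frac12$. Then all $|c^N_{M,w}|\le1$ for $N\ge N_0(\varphi)$: for large $M$ this follows from \eqref{split}, and for the finitely many other $M$ it follows from the convergence. For the sharp dyadic cutoff, we take $c^N_{M,w}=c_{M,w}\ind_{M\le N}$.

We use the labels $\nu=(M,w,\pm)$ and the fields
\[
Z_{(M,w,+)}=(1-\I L)^{-1}(\chi e^{it\Delta}f_{M,w},0),\qquad
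Z_{(M,w,-)}=(1-\I L)^{-1}(0,\chi e^{-it\Delta}\cj{f_{M,w}}).
\]
They are admissible. Both $\|DZ_\nu\|$ and $\E\|Z_\nu\|_{X^{\s,b}}$ are $O(M^{-\eps'}\jb w^{-d-1})$. So \eqref{data} holds, and $\sum_\nu\|Z_\nu\|_{X^{\s,b}}<\infty$ almost surely.

\smallskip\noindent
\textbf{Summing the series.} Define $U_\g$ by \eqref{rec}, with $\KK$ in place of every $\KK_n$. Let $\Theta=(C_6T^\kappa)^{-1/(p-1)}$, which is large for small $T$. Then $V_\g=\Theta^{|\g|-1}U_\g$ satisfies \eqref{rec} with $\KK_n=\Theta^{n-1}\KK$, and these operators have norm at most one. Apply Proposition \ref{PROP:series} with $K_0^{C_2}=\Theta^{1/4}$. We obtain an event $\Omega_T$ as in Definition \ref{DEF:LWP}\,(1), on which $\sum_\nu\|Z_\nu\|_{X^{\s,b}}<\infty$ and
\begin{equation}\label{geom}
\sum_{|\g|=j}\|U_\g\|_{X^{\s,b}}\le\Theta^{1-j+j/4}\le\Theta^{-j/4}\qquad(j\ge2).
\end{equation}

Let $c_N^\g$ be the product over $\nu\in\g$ of $c^N_{M,w}$ if $\nu=(M,w,+)$, and of $\cj{c^N_{M,w}}$ if $\nu=(M,w,-)$. For $N\ge N_0(\varphi)$, put
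\[
U_N=\sum_\g c_N^\g U_\g.
\]
Let $M(\g)$ be the largest $M$ occurring in $\g$. Then $U_\g$ is supported in $|\xi|\le|\g|M(\g)$, while $|c_N^\g|\les_{\varphi,N,r}M(\g)^{-r}$ for every $r$. By \eqref{geom}, the series therefore converges absolutely in $X^{r,b}$ for every $r$.

The maps $\NN_n$ have bounded symbols, so they are bounded on $H^r$ for $r>d/2$. We may thus rearrange the series, and we find that $U_N$ solves \eqref{fixed} with $f=\varphi(D/N)u_0^\omega$. The recursion is invariant under $(\psi^+,\psi^-)\mapsto(\cj{\psi^-},\cj{\psi^+})$, so $U_N=(u_N,\cj{u_N})$. Hence $u_N$ is the unique smooth solution on $[-T,T]$, which proves (2).

Since $|c_N^\g|\le1$ and $c_N^\g$ has a limit independent of $\varphi$, dominated convergence and \eqref{geom} show that $U_N$ converges in $X^{\s,b}$ to a limit independent of $\varphi$. This proves (3), and with it Theorems \ref{THM:conj} and \ref{THM:poly}. Remark \ref{RMK:series} also follows from \eqref{geom}, because multiplying the data by $\zeta\in[0,1]$ multiplies $c_N^\g$ by $\zeta^{|\g|}$.

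\smallskip\noindent
\textbf{The quadratic equation.} In Theorem \ref{THM:quad}, the mean of $u_N$ is constant in time and equals $g_0$. The function $v=u_N-g_0$ has mean zero, and the equation for $u_N$ is equivalent to
\[
i\partial_tv+\Delta v=[F](v)+(2c_1g_0+c_2\cj{g_0})v+(c_2g_0+2c_3\cj{g_0})\cj v.
\]
We have $|g_0|\le T^{-\kappa/2}$ outside an event of probability $e^{-T^{-\kappa}}$. Condition on $g_0$, and apply the argument above in case (A) with $p=p_*=2$, omitting the zero mode from the data. The constants are uniform in $g_0$, and Theorem \ref{THM:quad} follows.\qed

\section{Proof of Proposition \ref{PROP:ill}}\label{SEC:ill}

Write $u_N^{(j)}(t)=\sum_kv_k^{(j)}(t)e^{ik\cdot x-it|k|^2}$. Then $v_k^{(1)}=a_kg_k$, where $a_k=\jb k^{-s-d/2}\ind_{|k|\le N}$. We will show that
\begin{equation}\label{corr}
\big|\E\big[\cj{g_m}\,v_m^{(j)}(t)\big]\big|\longrightarrow\infty\qquad(N\to\infty).
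\end{equation}
By the Cauchy--Schwarz inequality, the second moment of $v_m^{(j)}(t)$ then tends to infinity. We conclude as in \cite{Liu}. This random variable is a Gaussian polynomial of degree $j$, so its $L^4$ and $L^2$ norms are comparable by hypercontractivity \cite[Theorem I.22]{Sim}. By the Paley--Zygmund inequality, its modulus exceeds half of its $L^2$ norm with probability bounded below. This rules out tightness.

\smallskip\noindent
\textbf{Case (i).} We have $v^{(2)}_0=0$, and for $n\neq0$,
\begin{align*}
v_n^{(2)}(t)&=-i\sum_ka_{k+n}a_k\,g_{k+n}\cj{g_k}\int_0^te^{-2it''n\cdot k}\,dt'',\\
v_m^{(3)}(t)&=-i\sum_n\int_0^te^{-2it'm\cdot n}\Big(v^{(1)}_{n+m}\cj{v_n^{(2)}}+v^{(2)}_{n+m}\cj{v_n^{(1)}}\Big)(t')\,dt'.
\end{align*}
The second product has charge $-1$, so it does not contribute to \eqref{corr}. For the first, note that $\E[\cj{g_m}g_{n+m}\cj{g_{k+n}}g_k]=\ind_{k=m}$ when $n\ne0$. Hence
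\[
\E\big[\cj{g_m}v_m^{(3)}(t)\big]=a_m\sum_{n\ne0}a_{n+m}^2\int_0^t\!\!\int_0^{t'}e^{-2i(t'-t'')m\cdot n}\,dt''dt'.
\]
The real part of the double integral is $\frac12|\int_0^te^{2it'm\cdot n}dt'|^2\ge0$. Keeping only the terms with $m\cdot n=0$, we get
\[
\operatorname{Re}\E\big[\cj{g_m}v_m^{(3)}(t)\big]\ge\frac{t^2a_m}2\sum_{\substack{n\ne0,\ m\cdot n=0\\|n+m|\le N}}\jb{n+m}^{-2s-d}.
\]
The sum runs over a lattice of rank $d-1\ge1$, so it diverges when $s\le-\frac12$.

\smallskip\noindent
\textbf{Case (ii).} Let $\Phi(k_0,\dots,k_p)=\sum_{i=0}^p|k_i|^2$. Then
\begin{align*}
v_k^{(p)}(t)&=-i\sum_{k_1+\dots+k_p=-k}\ \prod_{i=1}^pa_{k_i}\cj{g_{k_i}}\int_0^te^{it''\Phi(k,k_1,\dots,k_p)}\,dt'',\\
v_m^{(2p-1)}(t)&=-ip\sum_{k_1+\dots+k_p=-m}\ \prod_{i=1}^{p-1}a_{k_i}\cj{g_{k_i}}\int_0^te^{it'\Phi(m,k_1,\dots,k_p)}\,\cj{v_{k_p}^{(p)}(t')}\,dt'.
\end{align*}
In \eqref{corr}, the $p$ Gaussians of $\cj{v^{(p)}_{k_p}}$ must be paired with $\cj{g_m},\cj{g_{k_1}},\dots,\cj{g_{k_{p-1}}}$. By Wick's formula,
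\[
\E\big[\cj{g_m}v_m^{(2p-1)}(t)\big]=p\cdot p!\,a_m\sum_{k_1,\dots,k_{p-1}}\ \prod_{i=1}^{p-1}a_{k_i}^2\int_0^t\!\!\int_0^{t'}e^{i(t'-t'')\Phi}\,dt''dt',
\]
where $\Phi=\Phi(m,k_1,\dots,k_p)>0$ and $k_p=-m-k_1-\dots-k_{p-1}$. The imaginary part of the double integral is $(\Phi t-\sin\Phi t)/\Phi^2$. It has the sign of $t$, and it is comparable to $t/\Phi$ when $\Phi$ is large.

For large dyadic $M\le N$, the terms in which $|k_1|,\dots,|k_{p-1}|$ all have dyadic size $M$ therefore contribute at least $c_{t,m}M^{-2s(p-1)-2}$ in absolute value, where $c_{t,m}>0$. All these contributions have the same sign. Their sum over $M$ diverges when $s\le-\frac1{p-1}$, which proves \eqref{corr}.\qed

\end{document}
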